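# Thrifty lifts of convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body $C\subset\mathbb R^d$ with centroid at the origin can be approximated within a factor of $1+\epsilon$ by a projection of a polytope with at most $(\gamma/\epsilon)^{(d-1)/4}\ln(1/\epsilon)$ facets, where $\gamma$ is an absolute constant. This is roughly the square root of the number of vertices or facets needed when no projection is allowed. The exponent $(d-1)/4$ is optimal in every dimension. We also show that projections of polytopes with $d^k$ facets, for fixed $k$, cannot approximate all symmetric convex bodies within a factor of $o(\sqrt d)$. The main new tool is a count of near-incidences between boundary points and supporting hyperplanes of an arbitrary convex body, which we deduce from the Plancherel theorem.

## 1. Introduction and main results

We ask how many linear inequalities it takes to describe a convex body approximately. Let $C\subset\mathbb R^d$, $d\ge 2$, be a convex body with the origin as an interior point. A polytope $P$ approximates $C$ within a factor of $\tau>1$ if
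$$P\subset C\subset\tau P.$$
The classical cost of $P$ is the number of its vertices or facets. A linear program, however, may use extra variables. Its size is measured by the *extension complexity* $\operatorname{xc}(P)$, the least number of facets of a polytope, of any dimension, that can be mapped onto $P$ by an affine map. Such a polytope is called a *lift* of $P$.

The extension complexity never exceeds the number of vertices or the number of facets, and it can be much smaller. Ben-Tal and Nemirovski [BN01] approximate the Euclidean ball within a factor of $1+\epsilon$ with $\operatorname{xc}(P)=O\bigl(d\ln(1/\epsilon)\bigr)$. Their construction relies on the symmetries of the ball. What lifts can do for a general convex body was asked by Barvinok and Veomett [BV08]. Litvak, Rudelson and Tomczak-Jaegermann [L+14] showed that for constant $\tau$ the worst-case size is exponential in $d$.

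Our main result is that for small $\epsilon$ lifts save a square root over the classical worst-case bound, with no assumption of symmetry or smoothness.

**(1.1) Theorem.** *There is an absolute constant $\gamma$ with the following property. Let $C\subset\mathbb R^d$ be a convex body with centroid at the origin and let $0<\epsilon\le 1/2$. Then there is a polytope $P$ such that*
$$P\subset C\subset(1+\epsilon)P\qquad\text{and}\qquad \operatorname{xc}(P)\le\Bigl(\frac\gamma\epsilon\Bigr)^{(d-1)/4}\ln\frac1\epsilon .$$

If $C=-C$, we can make $P$ symmetric by passing to $P\cap(-P)$, which at most doubles the extension complexity.

For comparison, the volumetric argument needs about $(3/\epsilon)^d$ vertices for a symmetric body. Dudley [Du74] and Bronshtein and Ivanov [BI75] obtained the exponent $(d-1)/2$, with constants growing superexponentially in $d$. Barvinok [Ba14] took the square root of the volumetric bound uniformly in the dimension, with $\bigl(\gamma\epsilon^{-1/2}\ln(1/\epsilon)\bigr)^d$ vertices for symmetric bodies. Naszódi, Nazarov and Ryabogin [N+20] then reached $(\gamma/\epsilon)^{(d-1)/2}$ vertices for all convex bodies; see also [A+24]. The ball shows that the number of vertices or facets cannot be reduced further.

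To our knowledge, no smaller exponent has appeared in the literature for lifts of general convex bodies in any dimension $d\ge3$. In the plane, Shitov's bound for polygons [Sh14] gives $O(\epsilon^{-1/3})$. The closest earlier result is due to Kwan, Sauermann and Zhao [K+22]. They proved that, in fixed dimension, the convex hull of $N$ random points on the sphere has extension complexity of order $\sqrt N$ with high probability.

The exponent in Theorem 1.1 cannot be lowered, even for symmetric bodies and with a free choice of the center.

**(1.2) Theorem.** *For every $d\ge2$ and $0<\epsilon\le1/8$ there is a symmetric convex body $C\subset\mathbb R^d$ such that every polytope $P$ with $P\subset C\subset(1+\epsilon)P+a$ for some $a\in\mathbb R^d$ satisfies*
$$\operatorname{xc}(P)\ \ge\ \Bigl(\frac1{4\epsilon}\Bigr)^{(d-1)/4}\Bigl(12\,d\ln\frac1\epsilon\Bigr)^{-1/2}.$$

Let $N(d,\epsilon)$ be the least $N$ such that every convex body in $\mathbb R^d$ with centroid at the origin is approximated within a factor of $1+\epsilon$ by a polytope of extension complexity at most $N$. The two theorems immediately give the following.

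**(1.3) Corollary.** *Uniformly in $d\ge2$,*
$$\lim_{\epsilon\to0}\ \frac{\ln N(d,\epsilon)}{(d-1)\ln(1/\epsilon)}=\frac14 .$$
*Moreover, there are absolute constants $\gamma_1,\gamma_2>0$ such that*
$$\Bigl(\frac{\gamma_1}\epsilon\Bigr)^{(d-1)/4}\le N(d,\epsilon)\le\Bigl(\frac{\gamma_2}\epsilon\Bigr)^{(d-1)/4}\qquad\text{whenever}\qquad \exp(-2^d)\le\epsilon\le\frac18 .$$

For fixed $d$ and $\epsilon\to0$, our upper and lower bounds differ by a factor of order $\ln^{3/2}(1/\epsilon)$. We do not determine the correct power of the logarithm.

As in [Ba14], the origin can be placed elsewhere at a cost depending on the symmetry coefficient.

**(1.4) Corollary.** *There is an absolute constant $\gamma$ such that for every $\mu\ge1$, every convex body $C\subset\mathbb R^d$ with $-C\subset\mu C$, and every $0<\epsilon\le1/2$, there is a polytope $P$ with*
$$P\subset C\subset(1+\epsilon)P\qquad\text{and}\qquad\operatorname{xc}(P)\le\Bigl(\frac{\gamma\mu}\epsilon\Bigr)^{(d-1)/4}\ln\frac\mu\epsilon .$$

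Theorem 1.1 also has a matrix form. The *non-negative rank* of a matrix is the least number of non-negative matrices of rank one that sum to it.

**(1.5) Corollary.** *Let $r\ge3$ and $0<\epsilon\le1/2$. A matrix of rank $r$ and of any size, with all entries in $[\epsilon,1]$, has non-negative rank at most $c(r)\,\epsilon^{-(r-2)/4}\ln(1/\epsilon)$, where $c(r)$ depends on $r$ alone.*

Our last result is about lifts of polynomial size. By [Ba14], for large fixed $k$ and all large $d$, every symmetric body is approximated within a factor of $\gamma\sqrt{d/k}$ using $d^k$ vertices. The lower bounds given in [Ba14] for vertices and in [L+14] for lifts are of order $\sqrt{d/(k\ln d)}$. The argument that proves Theorem 1.2 shows that the upper bound has the correct order in $d$, even for lifts.

**(1.6) Theorem.** *For every positive integer $k$ and all $d\ge d_0(k)$ there is a symmetric convex body $C\subset\mathbb R^d$ for which no polytope $P$ with $\operatorname{xc}(P)\le d^k$ and no $a\in\mathbb R^d$ satisfy*
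$$P\subset C\subset\frac{\sqrt d}{9k}P+a .$$

The proof of Theorem 1.1 builds on an idea of [K+22]. Supporting hyperplanes are grouped into patches. A bounded number of non-negative functions accounts for all points far from a patch, and the functions accounting for the nearby points are shared among the patches. On the sphere, each point is near a bounded number of patches. This fails for general bodies: the apex of a cone lies on a whole family of supporting hyperplanes, and one supporting hyperplane of a cylinder contains a whole rim. Both phenomena can occur together and at many scales. We show in Proposition 3.2 that the *total* number of nearby pairs is nevertheless no larger than for the ball, up to a factor of $\gamma^d$. We then let each hyperplane choose the scale of its own patch.

The lower bounds use counting in the manner of Rothvoß [Ro13] and of [F+12] and [L+14]. We claim no novelty for that method.

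Section 2 sets up factorizations, cones, nets and an inequality for the Laplace transform. The results are proved in Section 3.

## 2. Preliminaries

Throughout, $n=d+1$. We write $a\lesssim b$ if $a\le\gamma^d b$ for an absolute constant $\gamma$. This notation absorbs factors of the form $\gamma^n$ and fixed powers of $d$.

**(2.1) Factorizations.** We use both directions of Yannakakis's correspondence [Ya91] between lifts and non-negative factorizations.

First, let $R$ be a polytope of positive dimension whose facets are given by inequalities $\lambda_i\ge0$, $i=1,\dots,N$, with $\lambda_i$ affine. By the Farkas lemma and the boundedness of $R$, every affine function that is non-negative on $R$ agrees on $R$ with a non-negative linear combination of $\lambda_1,\dots,\lambda_N$.

The other direction takes the following form.

**(2.1.1) Lemma.** *Let $X,Y\subset\mathbb R^d$ be non-empty finite sets, with the origin in the interior of $\operatorname{conv}Y$, and let $t>0$. Suppose that there are functions $a_1,\dots,a_N:X\to[0,\infty)$ and $b_1,\dots,b_N:Y\to[0,\infty)$ such that*
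$$t+\langle x,y\rangle=\sum_{i=1}^N a_i(x)b_i(y)\qquad\text{for all }x\in X,\ y\in Y.$$
*Then there is a polytope $P$ with $\operatorname{xc}(P)\le N$ and*
$$\operatorname{conv}X\subset P\subset\{x:\ t+\langle x,y\rangle\ge0\text{ for all }y\in Y\}.$$

*Proof.* We may assume that no $b_i$ vanishes identically. Let
$$R=\Bigl\{(x,\lambda)\in\mathbb R^d\times[0,\infty)^N:\ \ t+\langle x,y\rangle=\sum_i\lambda_ib_i(y)\ \text{ for all }y\in Y\Bigr\}.$$
On $R$ the vector $x$ is bounded, by the assumption on $Y$, and hence so is $\lambda$. Thus $R$ is a polytope with at most $N$ facets. Its projection $P$ to $\mathbb R^d$ satisfies both inclusions. ∎

**(2.2) Cones.** Let $C^\circ$ be the polar of $C$, let $C^*=-C^\circ$, and let $\|\cdot\|_C$ be the gauge of $C$. The cones
$$K=\{(t,x):\|x\|_C\le t\}\qquad\text{and}\qquad K^*=\{(t,y):\|y\|_{C^*}\le t\}$$
in $\mathbb R^n$ are dual to each other. In particular, $\langle u,v\rangle\ge0$ for $u\in K$ and $v\in K^*$. The vector $e=(1,0)$ is interior to both.

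We write $u\preceq u'$ if $u'-u\in K$, and we let $[u,u']=\{z:u\preceq z\preceq u'\}$. For $u\in\operatorname{int}K$ the set $[-u,u]$ is a symmetric convex body.

The *depth* of $u=(t,x)$ is $\rho(u)=t-\|x\|_C$. The depth is positively homogeneous and non-decreasing with respect to $\preceq$. It satisfies
$$\rho(u+se)=\rho(u)+s\qquad\text{and}\qquad\rho(u)e\preceq u.$$

The roles of $C$ and $C^*$ are interchangeable. For vectors named $v,w,q,\zeta$, the order, the intervals and the depth are those defined by $K^*$.

**(2.3) The characteristic function.** We need three classical inequalities for a convex body $D\subset\mathbb R^m$. Here $\gamma$ is an absolute constant.

- If the centroid of $D$ is the origin, then $m!\operatorname{vol}D\operatorname{vol}D^\circ\le\gamma^m$ (Blaschke–Santaló, see [Sc14]).
- If $D=-D$, then $m!\operatorname{vol}D\operatorname{vol}D^\circ\ge\gamma^{-m}$ (Bourgain–Milman [BM87]).
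- We have $\operatorname{vol}(D-D)\le4^m\operatorname{vol}D$ (Rogers–Shephard, see [Sc14]).

The Koszul–Vinberg characteristic functions of the two cones are
$$\varphi(u)=\int_{K^*}\exp\bigl(-\langle u,\zeta\rangle\bigr)\,d\zeta\qquad\text{and}\qquad\varphi^*(v)=\int_K\exp\bigl(-\langle z,v\rangle\bigr)\,dz,$$
for $u\in\operatorname{int}K$ and $v\in\operatorname{int}K^*$. They are homogeneous of degree $-n$ and non-increasing in the respective orders. We have $\varphi(e)=d!\operatorname{vol}C^*$ and $\varphi^*(e)=d!\operatorname{vol}C$. Hence
$$\varphi(e)\varphi^*(e)\lesssim n^n\qquad\text{if the centroid of $C$ is the origin.}\tag{2.3.1}$$

Let $\Sigma=\{\zeta\in K^*:\langle u,\zeta\rangle\le1\}$. Then $\varphi(u)=n!\operatorname{vol}\Sigma$. The polar of $[-u,u]$ is $\operatorname{conv}(\Sigma\cup-\Sigma)$, which contains $\Sigma$ and is contained in $\Sigma-\Sigma$. The three inequalities therefore give
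$$1\lesssim\varphi(u)\operatorname{vol}[-u,u]\lesssim1,\qquad\text{and likewise}\qquad1\lesssim\varphi^*(v)\operatorname{vol}[-v,v]\lesssim1.\tag{2.3.2}$$

**(2.4) Nets.** We use a conic version of the packings by Macbeath regions in [A+24]. For $0<\delta\le1$ let
$$S_\delta=\{(1+\delta,x):x\in\partial C\}.$$
For $u\in S_\delta$ let
$$B(u)=\bigl[\tfrac45u,\tfrac65u\bigr]=u+\tfrac15[-u,u].$$
Fix a maximal subset $U_\delta\subset S_\delta$ for which the sets $B(u)$ are pairwise disjoint. It is finite, because $S_\delta$ is bounded and $B(u)\supset u+\frac\delta5[-e,e]$.

For every $u'\in S_\delta$, the set $B(u')$ meets $B(u)$ for some $u\in U_\delta$, and then
$$\tfrac23u\preceq u'\preceq\tfrac32u.\tag{2.4.1}$$

Let $X_\delta=\{x:(1+\delta,x)\in U_\delta\}$. We claim that
$$(1-\delta/2)\,C\subset\operatorname{conv}X_\delta .\tag{2.4.2}$$
Indeed, let $y\in\partial C^\circ$. Choose $x'\in\partial C$ with $\langle x',y\rangle=1$ and let $u'=(1+\delta,x')$. By (2.4.1), some $u=(1+\delta,x)\in U_\delta$ satisfies $u\preceq\frac32u'$. Pairing this with $(1,-y)\in K^*$ gives $1+\delta-\langle x,y\rangle\le\frac32\delta$, that is, $\langle x,y\rangle\ge1-\delta/2$. This proves (2.4.2).

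The same construction applied to $C^*$ gives sets $V_\delta\subset K^*$ and $Y_\delta\subset\partial C^*$. They satisfy the analogues of (2.4.1) and (2.4.2).

**(2.5) The Laplace transform.** For the half-line, the $L^2$ boundedness of the Laplace transform is a classical fact going back to Hardy. We need it for an arbitrary cone and include a proof.

**(2.5.1) Lemma.** *Let $f$ and $g$ be bounded measurable functions with compact supports in $K$ and $K^*$ respectively. Then for all $t>0$,*
$$\Bigl|\iint\exp\bigl(-t\langle z,\zeta\rangle\bigr)f(z)g(\zeta)\,dz\,d\zeta\Bigr|\le\Bigl(\frac{2\pi}t\Bigr)^{n/2}\|f\|_2\|g\|_2 .$$

*Proof.* For complex $t$ with $\operatorname{Re}t\ge0$, let $F(t)$ be $t^{n/2}$ times the double integral. Then $F$ is continuous on this half-plane and holomorphic in its interior. Since $\langle z,\zeta\rangle\ge0$ on the supports, we have $|F(t)|\le|t|^{n/2}\|f\|_1\|g\|_1$.

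For purely imaginary $t\ne0$, the integral in $z$ is a dilated Fourier transform of $f$. The Plancherel theorem and the Cauchy–Schwarz inequality give
$$|F(t)|\le(2\pi)^{n/2}\|f\|_2\|g\|_2 .$$
Since $F$ grows at most polynomially, the Phragmén–Lindelöf principle extends this bound from the imaginary axis to the whole half-plane. ∎

## 3. Proofs

The first step bounds the number of net points whose regions $B(u)$ are small. Estimates of this kind, based on volume products, also underlie [N+20] and [A+24].

**(3.1) Lemma.** *For $0<\delta\le1$,*
$$\sum_{u\in U_\delta}\frac1{\operatorname{vol}B(u)}\lesssim\delta^{-d}\varphi(e)\qquad\text{and}\qquad\sum_{v\in V_\delta}\frac1{\operatorname{vol}B(v)}\lesssim\delta^{-d}\varphi^*(e).$$

*Proof.* By symmetry it suffices to prove the first bound. On $B(u)$ we have $\varphi\ge\varphi(\frac65u)$. By (2.3.2) and homogeneity,
$$\frac1{\operatorname{vol}B(u)}\lesssim\int_{B(u)}\varphi^2 .$$
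Let $K_1=\{z\in K:\langle z,e\rangle\ge1\}$. The sets $B(u)$ are disjoint and lie in $\frac45(\delta e+K_1)$. Using homogeneity again, we see that it is enough to prove
$$\int_{K_1}\varphi(\delta e+z)^2\,dz\lesssim\delta^{-d}\varphi(e).\tag{3.1.1}$$

The convolution of the indicator of $K^*$ with itself equals $\operatorname{vol}[0,\zeta]$ at $\zeta\in K^*$. Since $[0,\zeta]\subset[-\zeta,\zeta]$, it follows from (2.3.2) that
$$\varphi(u)^2=\int_{K^*}\exp\bigl(-\langle u,\zeta\rangle\bigr)\operatorname{vol}[0,\zeta]\,d\zeta\ \lesssim\ \int_{K^*}\frac{\exp\bigl(-\langle u,\zeta\rangle\bigr)}{\varphi^*(\zeta)}\,d\zeta .$$
For $z\in K_1$ and $\zeta\in\operatorname{int}K^*$ we have $\langle z,\zeta\rangle\ge\rho(\zeta)\langle z,e\rangle\ge\rho(\zeta)$. Hence
$$\int_{K_1}\exp\bigl(-\langle z,\zeta\rangle\bigr)\,dz\ \le\ \exp\bigl(-\rho(\zeta)/2\bigr)\,\varphi^*(\zeta/2)\ =\ 2^n\exp\bigl(-\rho(\zeta)/2\bigr)\,\varphi^*(\zeta).$$
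We combine the last two estimates and substitute $\zeta=(\|y\|_{C^*}+s,\,y)$, where $s=\rho(\zeta)\ge0$. This gives
$$\begin{aligned}\int_{K_1}\varphi(\delta e+z)^2\,dz&\lesssim\int_{K^*}\exp\bigl(-\delta\langle e,\zeta\rangle-\rho(\zeta)/2\bigr)\,d\zeta\\&\le2\int_{\mathbb R^d}\exp\bigl(-\delta\|y\|_{C^*}\bigr)\,dy=2\delta^{-d}\,d!\operatorname{vol}C^*,\end{aligned}$$
which is (3.1.1). ∎

The next statement is the key estimate. Its right-hand side does not depend on $\delta$.

**(3.2) Proposition.** *Suppose that the centroid of $C$ is the origin, and let $0<\eta\le\delta\le1$. Then*
$$\bigl|\{(u,v)\in U_\eta\times V_\delta:\ \langle u,v\rangle\le600\,\delta\}\bigr|\ \lesssim\ \eta^{-(d-1)/2}.$$

*Proof.* Let $I$ be the number of these pairs. Define
$$f_0=\sum_{u\in U_\eta}\frac{\mathbf 1_{B(u)}}{\operatorname{vol}B(u)},\qquad f(z)=\frac1\delta\int_0^\delta f_0(z-se)\,ds,\qquad g=\sum_{v\in V_\delta}\frac{\mathbf 1_{B(v)}}{\operatorname{vol}B(v)} .$$
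Then $f$ is supported in $K$ and $g$ in $K^*$. By disjointness and Lemma 3.1,
$$\|f_0\|_2^2\lesssim\eta^{-d}\varphi(e)\qquad\text{and}\qquad\|g\|_2^2\lesssim\delta^{-d}\varphi^*(e).$$

All points in the support of $f_0$ have depth between $\frac45\eta$ and $\frac65\eta$. So every line parallel to $e$ meets this support in a set of length at most $\eta$. By the Cauchy–Schwarz inequality,
$$f(z)^2\le\frac\eta{\delta^2}\int_0^\delta f_0(z-se)^2\,ds,\qquad\text{and hence}\qquad\|f\|_2^2\le\frac\eta\delta\|f_0\|_2^2 .$$
Together with (2.3.1), this yields
$$\|f\|_2\|g\|_2\ \lesssim\ \eta^{-(d-1)/2}\Bigl(\frac n\delta\Bigr)^{n/2}.\tag{3.2.1}$$

Suppose that $\langle u,v\rangle\le600\,\delta$. For $u'\in B(u)$, $v'\in B(v)$ and $0\le s\le\delta$,
$$\langle u'+se,v'\rangle\le\tfrac{36}{25}\langle u,v\rangle+\tfrac65\delta(1+\delta)\le900\,\delta .$$
Take $t=n/(900\,\delta)$ in Lemma 2.5.1 and expand the double integral as a sum over $U_\eta\times V_\delta$. The term of a pair $(u,v)$ is the average of $\exp\bigl(-t\langle u'+se,v'\rangle\bigr)$ over $u'$, $v'$ and $s$. All terms are non-negative, and $I$ of them are at least $\exp(-n)$. Therefore
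$$I\le\exp(n)\Bigl(\frac{1800\,\pi\delta}n\Bigr)^{n/2}\|f\|_2\|g\|_2,$$
and (3.2.1) completes the proof. ∎

We record one consequence. The origin lies in $\operatorname{conv}X_1$, so for each $v=(2,y)\in V_1$ there is $u=(2,x)\in U_1$ with $\langle x,y\rangle\le0$, and hence $\langle u,v\rangle\le4$. Proposition 3.2 with $\eta=\delta=1$ gives
$$|V_1|\lesssim1.\tag{3.2.2}$$

The following hashing lemma lets many small sets share a few functions, however the sets overlap.

**(3.3) Lemma.** *Let $L_1,\dots,L_M$ be subsets of a finite set $U$, each with at most $k$ elements, where $k,M\ge1$. There is a family $\mathcal F$ of at most $4k\bigl(1+8\ln(kM)\bigr)$ non-negative functions on $U$ with the following property. For each $i$ and each $u\in L_i$ there is a non-negative combination $\chi_{i,u}$ of members of $\mathcal F$, such that*
$$\chi_{i,u}(u)=1,\qquad\chi_{i,u}=0\ \text{ on }L_i\setminus\{u\},\qquad\sum_{u\in L_i}\chi_{i,u}\le2\ \text{ on }U.$$

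*Proof.* Let $m=\lfloor8\ln(kM)\rfloor+1$. Take $m$ independent uniformly random colorings of $U$ with $4k$ colors, and let $\mathcal F$ consist of the indicators of all their color classes.

Say that a coloring *isolates* $u$ in $L_i$ if no other element of $L_i$ has the color of $u$. This happens with probability at least $3/4$. By Hoeffding's inequality, the probability that fewer than $m/2$ colorings isolate $u$ in $L_i$ is at most $\exp(-m/8)<1/(kM)$. So we can fix the colorings in such a way that, for all $i$, every $u\in L_i$ is isolated in $L_i$ at least $m/2$ times.

Let $\chi_{i,u}$ be the average, over the colorings that isolate $u$ in $L_i$, of the indicator of the color class of $u$. The first two properties follow at once. Within one coloring, the classes of the isolated elements of $L_i$ are disjoint, and each has weight at most $2/m$. Summing over the $m$ colorings gives the third property. ∎

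### (3.4) Proof of Theorem 1.1

Let $\eta$ be the power of $1/2$ with $\epsilon/8<\eta\le\epsilon/4$. Put
$$U=U_\eta,\qquad W=\{(1,y):y\in Y_\eta\}\subset K^*,\qquad k=\bigl\lceil\eta^{-(d-1)/4}\bigr\rceil .$$
For $w\in\mathbb R^n$ let $\ell_w$ be the function $u\mapsto\langle u,w\rangle$ on $U$. For $u=(1+\eta,x)$ and $w=(1,y)\in W$ we have
$$\ell_w(u)=1+\eta+\langle x,y\rangle\ge0.$$
We construct $N\lesssim k\ln(1/\eta)$ non-negative functions on $U$ whose non-negative combinations include $\ell_w$ for all $w\in W$. Below we use that $1\le\langle u,e\rangle\le2$ on $U$.

*Step 1. Choosing the scales.* For $w\in W$ let
$$\nu_w(t)=\bigl|\{u\in U:\langle u,w\rangle\le t\}\bigr|.$$
Call $w$ *heavy* if $\nu_w(180\,\eta)>k$, and *light* otherwise.

If $w$ is heavy, then $v=w+\eta e\in V_\eta$ satisfies $\langle u,v\rangle\le182\,\eta$ for more than $k$ points $u\in U$. By Proposition 3.2, the number of heavy vectors is $\lesssim k^2/k=k$.

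If $w$ is light, let $\delta$ be the largest of the numbers $\eta,2\eta,4\eta,\dots,1$ for which $\nu_w(180\,\delta)\le k$. By (2.4.1) we can choose $v\in V_\delta$ with
$$\tfrac23v\preceq w+\delta e\preceq\tfrac32v.\tag{3.4.1}$$
We call $(\delta,v)$ the *patch* of $w$. Let $(\delta_i,v_i)$, $i=1,\dots,M$, be the distinct patches that occur. If there are none, the functions $\ell_w$ of the heavy vectors already form the required family. So we assume $M\ge1$.

Suppose that $(\delta,v)$ is the patch of $w$ and $\delta<1$. By the maximality of $\delta$, more than $k$ points $u\in U$ satisfy $\langle u,w\rangle\le360\,\delta$. For these points, (3.4.1) gives
$$\langle u,v\rangle\le\tfrac32(360\,\delta+2\delta)\le600\,\delta .$$
By Proposition 3.2, there are $\lesssim k$ patches for each $\delta<1$. By (3.2.2), the same holds for $\delta=1$. Hence
$$M\lesssim k\ln(1/\eta).\tag{3.4.2}$$

*Step 2. The points near a patch.* For each patch define
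$$A_i=\{u\in U:\langle u,v_i\rangle\le8\,\delta_i\}\ \subset\ L_i=\{u\in U:\langle u,v_i\rangle\le120\,\delta_i\}.$$
Let $w$ have patch $(\delta_i,v_i)$. By (3.4.1), every $u\in L_i$ satisfies $\langle u,w\rangle\le180\,\delta_i$. Thus $|L_i|\le k$.

Apply Lemma 3.3 to $L_1,\dots,L_M$. By (3.4.2), we get a family $\mathcal F$ with
$$|\mathcal F|\lesssim k\ln(1/\eta),$$
together with functions $\chi_{i,u}$. For $w\in\mathbb R^n$ define a function on $U$ by
$$r_{i,w}=\ell_w-\sum_{u\in A_i}\langle u,w\rangle\,\chi_{i,u}.\tag{3.4.3}$$
It depends linearly on $w$.

*Step 3. The points far from a patch.* The symmetric body $[-v_i,v_i]$ contains a $\frac13$-net, in its own norm, of at most $7^n$ points. The convex hull of this net contains $\frac23[-v_i,v_i]$. Multiply the net by $\frac34$ and translate it by $v_i-\delta_ie$. We obtain a set $G_i$ with $|G_i|\le7^n$ and
$$\bigl[\tfrac12v_i,\tfrac32v_i\bigr]\ \subset\ \delta_ie+\operatorname{conv}G_i\ \subset\ \bigl[\tfrac14v_i,\tfrac74v_i\bigr].$$
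By the first inclusion and (3.4.1), $\operatorname{conv}G_i$ contains every $w$ with patch $(\delta_i,v_i)$. By the second inclusion,
$$\tfrac14\langle z,v_i\rangle-2\delta_i\ \le\ \langle z,q\rangle\ \le\ \tfrac74\langle z,v_i\rangle\qquad\text{for }z\in U,\ q\in G_i.\tag{3.4.4}$$

We claim that $r_{i,q}(z)\ge0$ for all $q\in G_i$ and $z\in U$. There are three cases.

1. Let $z\in A_i$. The sum in (3.4.3) equals $\langle z,q\rangle$ at $z$, so $r_{i,q}(z)=0$.

2. Let $z\in L_i\setminus A_i$. The sum vanishes at $z$. Since $\langle z,v_i\rangle>8\,\delta_i$, (3.4.4) gives $r_{i,q}(z)=\langle z,q\rangle\ge0$.

3. Let $z\notin L_i$. Then (3.4.4) gives $\langle z,q\rangle\ge28\,\delta_i$. It also gives $\langle u,q\rangle\le14\,\delta_i$ for $u\in A_i$. Hence
$$r_{i,q}(z)\ge28\,\delta_i-14\,\delta_i\sum_{u\in A_i}\chi_{i,u}(z)\ge0.$$

*Step 4. The factorization.* Our family consists of the functions $\ell_w$ for heavy $w$, the members of $\mathcal F$, and the functions $r_{i,q}$ for $i\le M$ and $q\in G_i$. All are non-negative, and their number is
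$$N\ \lesssim\ k+|\mathcal F|+7^nM\ \lesssim\ k\ln(1/\eta).$$
Let $w$ be light, with patch $(\delta_i,v_i)$. Write $w=\sum_{q\in G_i}c_qq$ with $c_q\ge0$. By (3.4.3) and linearity,
$$\ell_w=\sum_{u\in A_i}\langle u,w\rangle\,\chi_{i,u}+\sum_{q\in G_i}c_q\,r_{i,q}.$$
The coefficients $\langle u,w\rangle$ are non-negative because $w\in K^*$. So every $\ell_w$, $w\in W$, is a non-negative combination of our $N$ functions.

We now apply Lemma 2.1.1 with $X=X_\eta$, $Y=Y_\eta$ and $t=1+\eta$. By (2.4.2) for $C$ and for $C^*$, it gives a polytope $P_0$ with $\operatorname{xc}(P_0)\le N$ and
$$(1-\eta/2)\,C\ \subset\ P_0\ \subset\ \frac{1+\eta}{1-\eta/2}\,C .$$
Since
$$\frac{1+\eta}{(1-\eta/2)^2}\le1+4\eta\le1+\epsilon,$$
a dilate $P$ of $P_0$ satisfies $P\subset C\subset(1+\epsilon)P$.

Finally, $N\lesssim\epsilon^{-(d-1)/4}\ln(1/\epsilon)$. This is the stated bound, because $\gamma^d\le(\gamma^8)^{(d-1)/4}$ for $d\ge2$ and $\gamma\ge1$. ∎

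Both lower bounds come from one counting lemma.

**(3.5) Lemma.** *Let $\tau\ge1$ and $0<\alpha<1/\tau$, and put $\theta=1/\tau-\alpha$. Let $Z\subset\mathbb R^d$ be a finite set of unit vectors with $|\langle z,z'\rangle|\le\alpha$ for all distinct $z,z'\in Z$. Let $N$ be an integer. Suppose that for every symmetric convex body $C\subset\mathbb R^d$ there are a polytope $P$ and a vector $a$ with $\operatorname{xc}(P)\le N$ and $P\subset C\subset\tau P+a$. Then*
$$|Z|\ln2\ \le\ 4N^2\ln\frac{8N}\theta .$$

*Proof.* The polytopes $P$ are $d$-dimensional, so $N\ge d+1\ge3$. For $A\subset Z$ let $C_A$ be the convex hull of $A$, $-A$ and the Euclidean ball of radius $\alpha$ centered at the origin. Let $P_A$ be an approximating polytope for $C_A$. Write $P_A=\pi_A(R_A)$, where $R_A$ has at most $N$ facets and $\pi_A$ is affine.

Scale the affine functions defining the facets of $R_A$ so that each has range $[0,1]$ on $R_A$. Adding zero functions if necessary, we obtain an affine map $\lambda_A:R_A\to[0,1]^N$. Let $\Pi_A$ be the orthogonal projection of $\mathbb R^{1+d+N}$ onto
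$$H_A=\operatorname{span}\bigl\{\bigl(1,\pi_A(\xi),\lambda_A(\xi)\bigr):\ \xi\in R_A\bigr\}.$$
We show that these projections are well separated.

Let $A\ne A'$, say $z\in A\setminus A'$. The width of $C_A$ in the direction $z$ is $2$, so the width of $P_A$ is at least $2/\tau$. Replacing $z$ by $-z$ if necessary, we find $x\in P_A$ with $\langle x,z\rangle\ge1/\tau$. Hence there is a vector
$$p=(1,x,\lambda)\in H_A\qquad\text{with}\qquad\lambda\in[0,1]^N,\quad\|p\|^2\le N+2.$$

On $C_{A'}$ we have $|\langle\cdot,z\rangle|\le\alpha$. So the affine function $\alpha-\langle\pi_{A'}(\xi),z\rangle$ takes values in $[0,2]$ on $R_{A'}$. By Section 2.1 it equals $\langle b,\lambda_{A'}(\xi)\rangle$ for some $b\ge0$, where we take $b_j=0$ for the added zero functions. Evaluating at a point where the $j$-th facet function equals $1$ shows that $b_j\le2$. Thus
$$p'=(-\alpha,z,b)\ \perp\ H_{A'}\qquad\text{and}\qquad\|p'\|^2\le4(N+2).$$
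It follows that
$$\bigl\langle(\Pi_A-\Pi_{A'})p,\ p'\bigr\rangle=\langle p,p'\rangle=-\alpha+\langle x,z\rangle+\langle\lambda,b\rangle\ge\theta .$$
Hence $\|\Pi_A-\Pi_{A'}\|\ge\theta/(2N+4)$ in the operator norm.

The $2^{|Z|}$ projections lie in the unit ball of a normed space of dimension $(1+d+N)^2\le4N^2$. Comparing volumes gives
$$2^{|Z|}\le\Bigl(1+\frac{4N+8}\theta\Bigr)^{4N^2}\le\Bigl(\frac{8N}\theta\Bigr)^{4N^2}.\qquad∎$$

### (3.6) Proof of Theorem 1.2

Take $\tau=1+\epsilon$ and $\alpha=1-2\epsilon$, so that $\theta\ge\epsilon$. Let $N$ be the least integer satisfying the hypothesis of Lemma 3.5; it exists by Theorem 1.1. By minimality, some symmetric body requires extension complexity $N$.

Let $Z$ be a maximal set as in the lemma. The sets $\{x:|\langle x,z\rangle|>\alpha\}$, $z\in Z$, cover the unit sphere. With $s=\sqrt{1-\alpha^2}\le\sqrt{4\epsilon}$, each of them has normalized measure
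$$\frac{\int_0^s t^{d-2}(1-t^2)^{-1/2}\,dt}{\int_0^1t^{d-2}(1-t^2)^{-1/2}\,dt}\ \le\ s^{d-1}.$$
Hence $|Z|\ge(4\epsilon)^{-(d-1)/2}$.

If $N>\epsilon^{-d}$, there is nothing to prove. Otherwise, since $\epsilon\le1/8$,
$$\ln(8N/\theta)\le(d+2)\ln(1/\epsilon)\le2d\ln(1/\epsilon).$$
Lemma 3.5 then gives $N^2\ge|Z|\big/\bigl(12\,d\ln(1/\epsilon)\bigr)$. ∎

### (3.7) Proof of Theorem 1.6

We use the nearly orthogonal vectors given by graphs of polynomials, as in Kautz and Singleton [KS64]. Let $d$ be large in terms of $k$, and choose a prime $p$ with $\sqrt d/2\le p\le\sqrt d$.

To each polynomial of degree at most $4k$ over $\mathbb F_p$, assign $p^{-1/2}$ times the indicator of its graph. This is a unit vector in $\mathbb R^{p^2}\subset\mathbb R^d$. Distinct polynomials agree at no more than $4k$ points. So we get a set $Z$ with
$$|Z|=p^{4k+1}\ge2^{-4k-1}d^{2k+1/2},$$
whose pairwise scalar products lie between $0$ and $\alpha=8k/\sqrt d$.

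Take $\tau=\sqrt d/(9k)$ and $N=d^k$, so that $\theta=k/\sqrt d$. For fixed $k$, the right-hand side in Lemma 3.5 is $O(d^{2k}\ln d)$. For large $d$ the conclusion of the lemma is therefore false, so its hypothesis fails for some symmetric body $C$. ∎

### (3.8) Proof of Corollary 1.4

Let $z$ be the centroid of $C$ and let $\epsilon'=\epsilon/(2\mu+2)$. Theorem 1.1, applied to $C-z$ and $\epsilon'$, gives a polytope $P$ of the required extension complexity with
$$(1-\epsilon')C+\epsilon'z\ \subset\ P\ \subset\ C.$$
Since $-z\in\mu C$, we have
$$(1-\epsilon/2)C-\epsilon'z\ \subset\ (1-\epsilon/2+\epsilon'\mu)C\ =\ (1-\epsilon')C .$$
Thus $(1-\epsilon/2)C\subset P$, and so $C\subset(1+\epsilon)P$. ∎

### (3.9) Proof of Corollary 1.5

Let $E$ be the $r$-dimensional span of the rows $s_i$ of the matrix. Regard the coordinates as linear functionals on $E$, and let $h$ be the centroid of their convex hull.

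A non-negative affine function on a compact convex set of dimension at most $r$ is at most $r+1$ times its value at the centroid. Hence every entry of $s_i$ is at most $(r+1)h(s_i)$. Also $h(s_i)\le1$. So
$$C=\operatorname{conv}\{s_i/h(s_i)\}$$
is a convex body in the $(r-1)$-dimensional affine space $\{h=1\}\subset E$, and all coordinates on $C$ lie in $[\epsilon,r+1]$.

The coordinates remain non-negative if we dilate $C$ about its centroid by the factor $1+\epsilon/(r+1)$. By Theorem 1.1, there is a polytope $P$ between $C$ and this dilate with
$$\operatorname{xc}(P)\le c(r)\,\epsilon^{-(r-2)/4}\ln(1/\epsilon).$$
By Section 2.1, each coordinate is a non-negative combination of the facet functions of an optimal lift of $P$. Evaluating these identities at preimages of the points $s_i/h(s_i)$ and multiplying by $h(s_i)$ gives a non-negative factorization of the matrix with $\operatorname{xc}(P)$ terms. ∎
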